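\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{conj}[thm]{Conjecture}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rmk}[thm]{Remark}
\newcommand{\BC}{\mathbb C}\newcommand{\BZ}{\mathbb Z}\newcommand{\BQ}{\mathbb Q}
\newcommand{\BX}{\mathbb X}\newcommand{\BG}{\mathbb G}
\newcommand{\CA}{\mathcal A}\newcommand{\CB}{\mathcal B}\newcommand{\CD}{\mathcal D}
\newcommand{\CT}{\mathcal T}\newcommand{\CU}{\mathcal U}
\newcommand{\Fg}{\mathfrak g}\newcommand{\Fh}{\mathfrak h}\newcommand{\Fs}{\mathfrak s}
\newcommand{\Ft}{\mathfrak t}\newcommand{\Fc}{\mathfrak c}\newcommand{\Fk}{\mathfrak k}
\newcommand{\Fl}{\mathfrak l}\newcommand{\Fm}{\mathfrak m}\newcommand{\Fn}{\mathfrak n}
\newcommand{\Fo}{\mathfrak o}\newcommand{\Fb}{\mathfrak b}\newcommand{\Fu}{\mathfrak u}
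\newcommand{\PGL}{\mathrm{PGL}}\newcommand{\GL}{\mathrm{GL}}\newcommand{\SL}{\mathrm{SL}}
\newcommand{\PGSp}{\mathrm{PGSp}}\newcommand{\PGSO}{\mathrm{PGSO}}
\newcommand{\Hom}{\mathrm{Hom}}\newcommand{\Ind}{\mathrm{Ind}}\newcommand{\Ad}{\mathrm{Ad}}
\newcommand{\vol}{\mathrm{vol}}\newcommand{\inv}{\mathrm{inv}}\newcommand{\tr}{\mathrm{tr}}
\newcommand{\std}{\mathrm{std}}\newcommand{\sgn}{\mathrm{sgn}}
\newcommand{\la}{\langle}\newcommand{\ra}{\rangle}

\begin{document}
\title[Epsilon dichotomy for Ginzburg-Rallis type models]
{The epsilon dichotomy for the Ginzburg-Rallis type models: the wild case}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study seven $p$-adic models of Ginzburg-Rallis type, among them those of
$\PGL_6$, $\PGSp_{10}$, $\PGSO_{12}$ and $E_7$, when $p$ does not divide the
order of the Weyl group. For every sufficiently wildly ramified discrete
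parameter, we prove that the Vogan packet has exactly one distinguished member,
and we compute its label in terms of root numbers. This proves the epsilon
dichotomy conjecture of Wan and Zhang for asymptotically all supercuspidal
packets, after a correction for $E_7$, where the conjecture as stated turns out
to be false. The proof combines an exact multiplicity formula in terms of the
moment map with a reciprocity formula for the fibers of that map.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction and Main Result}

\subsection{The Ginzburg-Rallis type models}
The period introduced in \cite{GR00} is expected to detect the central value of
the exterior cube $L$-function of $\GL_6$. Wan and Zhang \cite{WZ25,WZ22} found
that it belongs to a family of periods which ends with the group $E_7$. We first
describe the members of this family that we treat.

Let $F$ be a finite extension of $\BQ_p$ and $\psi$ a nontrivial character of
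$F$. Let $G$ be one of the split adjoint groups in the following table, with Lie
algebra $\Fg$, Weyl group $W$ and dual group $\hat G$. The last two columns are
explained in Section 3.
\begin{center}
\small
\begin{tabular}{|c|c|c|c|c|c|}\hline
$G$ & orbit of $\Xi$ & $\rho$ & $\dim\rho$ & $d_1,d_2$ & $d_3',d_4',\dots$\\ \hline
$\PGL_2^3$ & $0$ & $\std\otimes\std\otimes\std$ & 8 & $1,1$ & none\\
$\PGL_6$ & $(3,3)$ & $\wedge^3$ & 20 & $2,3$ & $2,3$\\
$\PGSp_6\times\PGL_2$ & $(3,3)\times0$ & $\mathrm{Spin}_7\otimes\std$ & 16 & $1,3$ & $2$\\
$\PGSO_8\times\PGL_2$ & $(4,4)\times0$ & $\mathrm{HSpin}_8\otimes\std$ & 16 & $1,3$ & $2,4$\\
$\PGSp_{10}$ & $(5,5)$ & $\mathrm{Spin}_{11}$ & 32 & $3,5$ & $2,4$\\
$\PGSO_{12}$ & $(6,6)$ & $\mathrm{HSpin}_{12}$ & 32 & $3,5$ & $2,4,6$\\
$E_7$ & $E_6$ & minuscule & 56 & $5,9$ & $2,6,8,12$\\ \hline
\end{tabular}
\end{center}
Fix an $\mathfrak{sl}_2$-triple $(\Xi^+,h,\Xi)$ in $\Fg$ with $\Xi$ in the given
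nilpotent orbit. The eigenvalues of $h$ on $\Fg$ are even. They define a
parabolic subgroup $P=MU$, where $\Fu$ is the sum of the positive eigenspaces,
and the adjoint group of $M$ is $\PGL_2^3$. The connected centralizer of the
triple is a product of copies of $\PGL_2$. Let $H_0\simeq\PGL_2$ be its diagonal,
and put
$$H=H_0\ltimes U,\qquad \psi_H(h_0\exp Y)=\psi(\la\Xi,Y\ra),$$
where $\la\cdot,\cdot\ra$ is the Killing form. The standard cocharacter $\varpi$
of $H_0$ is a minuscule cocharacter of $G$. The representation $\rho$ of $\hat G$
with extreme weight $\varpi$ is symplectic, and it is the one in the table.

The first row is the trilinear model and the second is the Ginzburg-Rallis
model. The others are Models 7, 8, 6, 9 and 10 of \cite{WZ22}, with trivial
central character in the two product cases.

Let $D$ be the quaternion division algebra over $F$. Twisting by its class in
$H^1(F,H_0)$ gives a second model $(G_D,H_D,\psi_H)$. For an irreducible smooth
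representation $\pi$ of $G(F)$ we put
$$m(\pi)=\dim\Hom_{H(F)}(\pi,\psi_H),$$
and likewise for $G_D(F)$. On the remaining inner forms we put $m(\pi)=0$.

Let $\phi$ be a discrete $L$-parameter, $S_\phi\subset\hat G$ its centralizer and
$\Pi_\phi$ its Vogan packet. The members of $\Pi_\phi$ are labeled by the
irreducible representations of $S_\phi$. For $s\in S_\phi$, let $\rho_s$ be the
$(-1)$-eigenspace of $\rho(s)$. We write $\epsilon(V)$ for
$\epsilon(\frac12,V,\psi)$.

\begin{conj}[Wan-Zhang, {\cite[Section 1.1]{WZ22}}]\label{conj}
The function $s\mapsto\epsilon(\rho_s\circ\phi)$ is a character of $S_\phi$. The
member of $\Pi_\phi$ with this label has multiplicity $1$, and all other members
have multiplicity $0$.
\end{conj}

For the trilinear model the problem goes back to Prasad \cite{P90,P07}. For
$\GL_6$, Wan \cite{Wan15} used a local trace formula, following Waldspurger
\cite{W10}, to show that the multiplicities add up to $1$ over each supercuspidal
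packet. That argument does not say which member is distinguished. In \cite{WZ22},
Conjecture \ref{conj} is reduced to statements about smaller models, assuming a
multiplicity formula which is not proved there for $E_7$. The reduction does not
apply to discrete packets with $|\Pi_\phi(G)|=1$, and these are left open. The
obstacle is that $\rho$ is not of twisted endoscopic type, so the method used for
the Gan-Gross-Prasad models gives no access to its root number.

\subsection{Main results}
Let $e$ be the ramification index of $F/\BQ_p$, and put
$$R=13(\dim G)^2\,\frac{e}{p-1}.$$
Let $I^{R+}\subset W_F$ be the ramification subgroup in the upper numbering.

\begin{defn}
A discrete parameter $\phi$ is \emph{wild} if $I^{R+}$ has no nonzero fixed vector
in $\rho\circ\phi$, and its fixed space in $\Ad\circ\phi$ has dimension
$\mathrm{rank}\,G$.
\end{defn}

If $p$ is so large that $R<1/|W|$, then $I^{R+}$ can be replaced here by the wild
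inertia subgroup. For $p\nmid|W|$, a wild parameter is regular supercuspidal, and
its packet and labeling have been constructed by Kaletha \cite{K19}; see also
\cite{FKS}. These are the packets we use.

In Section 2.2 we define a sign $o_s(\phi)$. It records the obstruction to
lifting $\phi$ to a certain double cover of the centralizer of $s$.

\begin{thm}\label{main}
Assume that $p\nmid|W|$, and let $\phi$ be wild. Then
$$\omega_\phi(s)=\epsilon(\rho_s\circ\phi)\,o_s(\phi)$$
is a quadratic character of $S_\phi$. The member of $\Pi_\phi$ with label
$\omega_\phi$ has multiplicity $1$, and all other members have multiplicity $0$.
\end{thm}

\begin{cor}\label{maincor}
Assume that $p\nmid|W|$.
\begin{enumerate}
\item If $\phi$ is wild, the distinguished member of $\Pi_\phi$ is a
representation of $G(F)$ when $\epsilon(\rho\circ\phi)=1$, and of $G_D(F)$ when
$\epsilon(\rho\circ\phi)=-1$.
\item For $G\ne E_7$, Conjecture \ref{conj} holds for all wild $\phi$. For
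$G=E_7$, it holds for all wild $\phi$ such that no element of $S_\phi$ has a
centralizer of type $A_3\times A_1\times A_3$.
\item For $G=E_7$, there are wild parameters for which Conjecture \ref{conj} is
false.
\end{enumerate}
\end{cor}

These statements are unconditional. They include packets with $|\Pi_\phi(G)|=1$,
such as those attached to the unramified Coxeter torus. We also obtain a closed
formula for $\epsilon(\rho\circ\phi)$ as a single Hilbert symbol; see
\eqref{hilbert}.

Almost every supercuspidal parameter is wild, in the following sense. When
$p\nmid|W|$, such a parameter comes from an anisotropic torus $S$ and a character
$\theta$ of $S(F)$. If it is not wild, then $\theta$ is trivial on one of finitely
many fixed $p$-adic subgroups of positive dimension (see Section 2.3). Hence,
among the characters of $S(F)$ of depth at most $n$, the exceptions have
proportion $O(q^{-n})$, where $q$ is the order of the residue field. We do not
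prove the conjecture for these exceptional parameters, for parameters that are
nontrivial on $\SL_2$, or for $p\mid|W|$.

\subsection{Organization of the paper and remarks on the proofs}
A wild parameter determines a regular element $\xi$ in the Lie algebra of an
anisotropic torus $S$. The members of $\Pi_\phi$ correspond to the rational
classes in the stable class of $\xi$. The proof rests on two formulas.

The first is a multiplicity formula: a member is distinguished exactly when its
class meets the affine space $\Xi+\Fh^\perp$. This singles out an element $\CT$ of
$H^1(F,S)$. The second is a reciprocity formula, which expresses $\CT$ through
values of characters at the weights of $\rho$. It is proved over a number field.
Both sides satisfy a product formula, so it is enough to compare them at places
where at most one root or weight degenerates. This avoids any computation with
the Tits group beyond $\SL_2$.

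The first formula is an instance of the orbit method, in the spirit of Howe
\cite{H77} and of the work of Nelson and Venkatesh \cite{NV} on real
Gan-Gross-Prasad pairs. The slice in Section 3 and the change of variables in
Section 6.3 extend those of \cite[Section 8]{Wan15}. The use of the
Fr\"ohlich-Queyrut theorem to test a conjecture of this kind on explicit packets
goes back to Gross and Reeder \cite{GRe}. That $\CT$ should be governed by the
weights of $\rho$ is suggested by Teleman's description of Coulomb branches
\cite{T21} and by relative Langlands duality \cite{BZSV}. The parity condition
behind $o_s$ is the anomaly condition of \cite{BZSV}.

Section 2 recalls the packets and defines $o_s$. Section 3 studies
$\Xi+\Fh^\perp$. In Section 4 we state the two formulas, and in Section 5 we
deduce the main results from them. They are proved in Sections 6 and 7. Appendix
A determines when $o_s$ is nontrivial and gives the counterexample.

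\section{Preliminaries}

\subsection{Notation and conventions}
Let $v$ be the valuation on $\bar F$ with $v(F^\times)=\BZ$. We take $\psi$ trivial
on the maximal ideal and nontrivial on the ring of integers. This is harmless,
since the adjoint torus rescales $\Xi$, and the root number of a representation
with trivial determinant does not depend on $\psi$. Put
$$\delta=\frac{3e}{p-1}.$$
The coefficients of degree $n$ of the exponential, logarithm and
Campbell-Hausdorff series have valuation at least $-(n-1)\delta/3$.

The groups $G$ and $H$ are defined over $\BQ$. Let $T\subset G$ be a split maximal
torus, $\BX=X_*(T)=X^*(\hat T)$, and $\Fc=\Fg/\!/G=\Ft/W$. Let
$\Lambda=W\varpi\subset\BX$ be the set of weights of $\rho$. All weights have the
same length, and none is proportional to a coroot. We identify $\Fg$ with its dual
by the Killing form. For $\mu\in\BX$ and $\xi\in\Ft$ put
$$a_\mu=a_\mu(\xi)=\la d\mu(1),\xi\ra .$$
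We call $\xi$ \emph{generic} if $a_\mu\neq0$ for all coroots $\mu$ and all
$\mu\in\Lambda$. The same word is used for its image in $\Fc$.

Let $k$ be a field of characteristic zero with Galois group $\Gamma$. Let
$\xi\in\Ft(\bar k)$ be generic, with image $c\in\Fc(k)$. The rule
$\gamma(\xi)=\omega(\gamma)^{-1}\xi$ defines a homomorphism $\omega:\Gamma\to W$.
Let $S$ be the torus with cocharacter lattice $\BX$ and Galois action $\omega$.
Then $\xi\in\Fs(k)$ and $\gamma(a_\mu)=a_{\omega(\gamma)\mu}$. We write $k_\mu$ for
the field of definition of $\mu$, and call $\mu$ \emph{symmetric} if $-\mu$ is in
its Galois orbit. If $k$ is local and $\theta$ is a character of $S(k)$, we put
$\theta_\mu=\theta\circ N_{k_\mu/k}\circ\mu$, a character of $k_\mu^\times$.

\subsection{The sign $o_s$}
Let $s\in\hat T$. Since $\hat G$ is simply connected, the centralizer $\hat G_s$ is
connected \cite{St75}. Its Weyl group $W_s$ is the stabilizer of $s$ in $W$, and is
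generated by the reflections $s_\alpha$ with $\alpha^\vee(s)=1$. The set of weights
of $\rho_s$ is
$$\Lambda_s=\{\lambda\in\Lambda:\lambda(s)=-1\}=-\Lambda_s.$$
Let $\sigma\in\BX$ be the sum of a set of representatives of $\Lambda_s/\pm1$. Its
class modulo $2\BX$ is well defined and $W_s$-invariant. For a root $\alpha$ of $G$
put
$$\CD_\alpha=\{\lambda\in\Lambda_s:\la\alpha,\lambda\ra=1\}.$$
Then $\la\alpha,\sigma\ra\equiv|\CD_\alpha|\pmod 2$.

If $\alpha^\vee(s)=1$, then $\lambda\mapsto\alpha^\vee-\lambda$ is an involution of
$\CD_\alpha$ without fixed points, so $|\CD_\alpha|$ is even. This has two
consequences. First,
\begin{equation}\label{even}
W_s\text{ acts on }\Lambda_s\text{ by even permutations.}
\end{equation}
Second, the lattice
$$\BX_1=\{(x,n): n\in\BZ,\ x\in\BX+n\sigma/2\},$$
with the roots $(\alpha^\vee,0)$ for $\alpha^\vee(s)=1$, is the root datum of a
central extension $\hat G_{s,1}$ of $\hat G_s$ by $\BG_m$. Let $\hat T_1$ be its
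maximal torus. The element $d=(0,2)$ is a character of $\hat G_{s,1}$. It restricts
to the square on the central $\BG_m$, and
\begin{equation}\label{sigmad}
\sigma+d\in2\BX_1 .
\end{equation}

A parameter $\phi:W_F\to\hat G_s$ has a lift $\phi_1:W_F\to\hat G_{s,1}$ by
\cite{Lab}. Viewing $d\circ\phi_1$ as a character of $F^\times$, we define
$$o_s(\phi)=(d\circ\phi_1)(-1).$$
Another lift changes $d\circ\phi_1$ by a square, so this is well defined. If
$\sigma\in2\BX$, then $d$ is itself a square and $o_s(\phi)=1$.

\subsection{Wild parameters and their packets}
Assume that $p\nmid|W|$, and let $\phi$ be wild. The connected centralizer of
$\phi(I^{R+})$ is a maximal torus, which we take to be $\hat T$. So $\phi$ is
trivial on $\SL_2$ and has values in the normalizer of $\hat T$. Its image $\omega$
in $W$ defines a tame anisotropic torus $S$. We recall the following from
\cite[Sections 3 and 5]{K19}.

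\begin{itemize}
\item[(K1)] We have $S_\phi=\hat T^{\omega}$. Moreover $\phi=\phi_\theta\cdot\phi_0$,
where $\phi_0$ is a tame lift of $\omega$ to the normalizer of $\hat T$, and
$\phi_\theta$ is the cocycle attached to a character $\theta$ of $S(F)$.
\item[(K2)] The members $\pi_j$ of $\Pi_\phi$ are indexed by the rational classes of
admissible embeddings $j$ of $S$ into inner twists of $G$. These classes form a
torsor under $H^1(F,S)$. The representation $\pi_j$ is obtained by Yu's
construction \cite{Yu} from a character of $jS(F)$ which agrees with $\theta$ on
$S(F)_{0+}$.
\item[(K3)] If $\pi_{j_0}$ is the generic member, the label of $\pi_j$ is the
character of $S_\phi$ which corresponds to $\inv(j_0,j)\in H^1(F,S)$ under
Tate-Nakayama duality.
\end{itemize}
The quadratic twist introduced in \cite{FKS} does not affect what follows. The
sign conventions in (K3) do not matter either, because the class that we will
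find is killed by $2$.

Choose $\xi\in\Fs(F)$ such that
\begin{equation}\label{xi}
\theta(\exp Y)=\psi(\la\xi,Y\ra)\qquad(Y\in\Fs(F)_{\delta+}).
\end{equation}
Then $\theta_\mu(\exp u)=\psi(\tr(a_\mu u))$ for $v(u)>\delta$. That $\phi$ is wild
means that $\theta_\mu$ has depth greater than $R$, measured by $v$, for all
coroots $\mu$ and all $\mu\in\Lambda$. Equivalently,
\begin{equation}\label{deep}
r_\mu:=-v(a_\mu)>R\qquad\text{for all these }\mu .
\end{equation}
In particular $\xi$ is generic. The classes of embeddings in (K2) correspond to the
rational classes of the elements $\xi_j=dj(\xi)$.

\section{The Affine Space $\Xi+\Fh^\perp$}

\subsection{The slice}
Put $\CA=\Xi+\Fh^\perp$. It is stable under $H$. By \cite[Lemma 2.1]{GG}, the action
of $U$ gives an isomorphism
$$U\times\big(\Xi+(\Fg^{\Xi^+}\cap\Fh_0^\perp)\big)\simeq\CA .$$
Let $V_n$ be the $\mathfrak{sl}_2$-module of highest weight $n$. Under the triple
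and $H_0$ we have
$$\Fg=\Fh_0\oplus(V_{2d_1-2}\oplus V_{2d_2-2})\otimes\mathfrak{sl}_2\oplus
\bigoplus_i V_{2d_i'-2},$$
with $d_1,d_2,d_i'$ as in the table. For the classical groups this follows from
the Clebsch-Gordan formula. For $E_7$ it follows from
$\mathfrak e_7=\mathfrak f_4\oplus(\mathbf{26}\oplus\mathbf 1)\otimes\mathfrak{sl}_2$,
where $\Xi$ is regular in $\mathfrak f_4$ and $\mathbf{26}=V_8\oplus V_{16}$.

Thus a point of the slice consists of two elements $Y_1,Y_2\in\mathfrak{sl}_2$, on
which $H_0$ acts by conjugation, and of some invariant coordinates. Define
$$Y_iY_j+Y_jY_i=2u_{ij},\qquad \Delta=u_{12}^2-u_{11}u_{22}.$$

\begin{lem}\label{slice}
\begin{enumerate}
\item The functions $u_{11},u_{12},u_{22}$ and the invariant coordinates form a
system of coordinates on $\Fc$.
\item Over $\{\Delta\neq0\}$, the map $\CA\to\Fc$ is an $H$-torsor, and all points
of $\CA$ are regular in $\Fg$.
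\item Up to a nonzero constant, $\Delta^2=\prod_{\lambda\in\Lambda}a_\lambda$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) These functions are coordinates on $\CA/\!/H$. Their degrees are
$2d_1,d_1+d_2,2d_2$ and the $d_i'$, which by the table are the degrees of the basic
invariants of $G$. The graded map $\CA/\!/H\to\Fc$ is surjective. Indeed, $H_0$ has
a free open orbit on the flag variety $(\mathbb P^1)^3$ of $M$. So there is a Borel
subalgebra $\Fb$ with $\Fg=\Fh\oplus\Fb$. Then $\Fg=\Fh^\perp\oplus[\Fb,\Fb]$, and
$\CA$ meets every coset of $[\Fb,\Fb]$. The Jacobian of our map is therefore nonzero
and of degree zero. A graded map with constant nonzero Jacobian is an isomorphism.

(2) The group $\PGL_2=\mathrm{SO}_3$ acts simply transitively on the pairs
$(Y_1,Y_2)$ with a given nondegenerate Gram matrix. This gives the first claim. In
particular $\Fg\to\Fc$ is smooth at these points, so they are regular by Kostant's
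criterion.

(3) Every point of $\{\Delta=0\}$ is the image of a point $\eta$ of the slice with
$Y_1,Y_2$ diagonal. Such an $\eta$ is fixed by $\varpi(\BG_m)$ and orthogonal to
$d\varpi(1)\in\Fh_0$. Its semisimple part is thus conjugate to some $\xi\in\Ft$ with
$a_\varpi(\xi)=0$. So $\{\Delta=0\}$ lies in $\{\prod a_\lambda=0\}$, which is an
irreducible hypersurface of $\Fc$ because $W$ is transitive on $\Lambda$. Since
$\Delta$ is irreducible, $\prod a_\lambda$ is a constant times a power of $\Delta$.
The power is $2$, because $\dim\rho=4(d_1+d_2)$.
\end{proof}

\subsection{The torsor $\CT$}
Let $c\in\Fc(k)$ be generic, and let $y_c\in\Fg(k)$ be the point of the Kostant
section over $c$. A choice of $\xi\in\Ft(\bar k)$ over $c$ identifies the centralizer
of $y_c$ with $S$. By Lemma \ref{slice},
$$\CT(c)=H\backslash\{g\in G:\Ad(g)y_c\in\CA\}$$
is an $S$-torsor. We also write $\CT(c)$ for its class in $H^1(k,S)$.

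Now let $k=F$. If $G'$ is an inner twist of $G$ and $\eta\in\Fg'(F)$ lies over $c$,
let $\inv(\eta)\in H^1(F,S)$ be the class of $\{g:\Ad(g)y_c=\eta\}$. This invariant
classifies the pairs $(G',\eta)$ up to isomorphism. Both $\CT(c)$ and $\inv(\eta)$
are locally constant, as $c$ and $\eta$ vary.

\begin{lem}\label{orbit}
There is exactly one model, namely $(G,H)$ or $(G_D,H_D)$, whose affine space has an
$F$-point over $c$. These points form one orbit under the $F$-points of the
corresponding form of $H$. An element $\eta$ over $c$ is rationally conjugate to
such a point if and only if $\inv(\eta)=\CT(c)$. If $u_{11}(c)\ne0$, the model is
$(G,H)$ if and only if the Hilbert symbol $(u_{11}(c),\Delta(c))$ is $1$.
\end{lem}

\begin{proof}
The fiber of $\CA$ over $c$ is an $H$-torsor. Its class in
$H^1(F,H)=H^1(F,\PGL_2)$ is the quaternion algebra generated by elements $Y_1,Y_2$
with the given $u_{ij}$. This algebra is $(u_{11},\Delta)$ when $u_{11}\ne0$. The
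torsor becomes trivial after twisting by this class, and by no other. If $\eta_c$ is
a rational point of the twisted fiber, then $g\mapsto Hg$ identifies the torsor
defining $\inv(\eta_c)$ with $\CT(c)$. Finally, $G$ and $G_D$ give different classes
in $H^1(F,G)\simeq\pi_1(G)$, namely $0$ and the class of $\varpi$. The lemma follows.
\end{proof}

\section{Statement of the Two Formulas}

\subsection{The multiplicity formula}
We include the Whittaker model of $G$, in order to locate the generic member of the
packet. For it, $H$ is a maximal unipotent subgroup and $\Xi$ is regular nilpotent.
Then $\CA\to\Fc$ is an $H$-torsor everywhere, and $\CA$ contains a Kostant section.

\begin{thm}\label{mult}
Assume that $p\nmid|W|$, and let $\phi$ be wild. Let $\pi_j\in\Pi_\phi$ be a
representation of $G'(F)$. Let $(H,\psi_H,\CA)$ be the model of Section 1.1 on $G'$,
or the Whittaker model if $G'=G$. Then
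$$\dim\Hom_{H(F)}(\pi_j,\psi_H)=
\begin{cases}1&\text{if }\Ad(G'(F))\xi_j\text{ meets }\CA(F),\\
0&\text{otherwise.}\end{cases}$$
\end{thm}

\subsection{The reciprocity formula}
Let $k$ be any local field of characteristic zero and let $s\in\hat T$. Let
$\xi\in\Ft(\bar k)$ be generic, and assume that its $W_s$-orbit is defined over $k$.
Then $\omega$ has values in $W_s$. Choose any lift
$$\phi_1:W_k\longrightarrow N_{\hat G_{s,1}}(\hat T_1)$$
of $\omega$. Such lifts exist, over local and over global fields, by
\cite[Lemma 4]{L79}. For $\lambda\in\Lambda_s$, let $\chi_\lambda$ be the character of
$k_\lambda^\times$ by which $W_{k_\lambda}$ acts on the weight line of $\lambda$. Thus
$$\rho_s\circ\phi_1=\bigoplus_{\lambda\in\Lambda_s/\Gamma}
\Ind_{k_\lambda}^k\chi_\lambda .$$
Let $\BC[\Lambda_s]$ be the permutation representation of $\Gamma$. By \eqref{even}
it has trivial determinant, so its root number does not depend on the additive
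character. Define
\begin{equation}\label{b}
b_s(\xi)=\epsilon(\BC[\Lambda_s])\cdot(d\circ\phi_1)(-1)\cdot
\prod_{\lambda\in\Lambda_s/\Gamma}\chi_\lambda(a_\lambda)^{-1}.
\end{equation}

\begin{lem}\label{indep}
The number $b_s(\xi)$ does not depend on $\phi_1$.
\end{lem}

\begin{proof}
Let $S_1$ be the torus with cocharacter lattice $\BX_1$. Two lifts differ by the
cocycle of a character $\theta'$ of $S_1(k)$. This multiplies $\chi_\lambda$ by
$\theta'_\lambda$, and $d\circ\phi_1$ by $\theta'\circ d$. Since
$a_{-\lambda}=-a_\lambda$, we have
\begin{equation}\label{twist}
\prod_{\lambda\in\Lambda_s/\Gamma}\theta'_\lambda(a_\lambda)
=\theta'\Big(\prod_{\lambda\in\Lambda_s}\lambda(a_\lambda)\Big)=\theta'(\sigma(-1)).
\end{equation}
By \eqref{sigmad}, $\sigma(-1)=d(-1)$ in $S_1(k)$, so the two changes cancel.
\end{proof}

Let $c\in\Fc(k)$ be the image of $\xi$. Since $s\in\hat T^\omega$, it can be paired
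with $H^1(k,S)$.

\begin{thm}\label{recip}
If $k$ is $p$-adic, then $\la\CT(c),s\ra=b_s(\xi)$.
\end{thm}

There is no restriction here on $p$ or on the ramification of $S$.

\section{Proof of Theorem \ref{main}}

In this section we assume Theorems \ref{mult} and \ref{recip}. Let $\phi$, $\theta$
and $\xi$ be as in Section 2.3, and let $c\in\Fc(F)$ be the image of $\xi$.

\begin{lem}\label{eps}
For $s\in S_\phi$ we have $\epsilon(\rho_s\circ\phi)\,o_s(\phi)=b_s(\xi)$.
\end{lem}

\begin{proof}
Compute \eqref{b} with a lift $\phi_1$ of $\phi$. We must show that
\begin{equation}\label{epsformula}
\epsilon(\rho_s\circ\phi)=\epsilon(\BC[\Lambda_s])
\prod_{\lambda\in\Lambda_s/\Gamma}\chi_\lambda(a_\lambda)^{-1}.
\end{equation}
Root numbers are inductive in degree zero, and the trivial character has root number
$1$. Hence the left side is $\epsilon(\BC[\Lambda_s])\prod\epsilon(\chi_\lambda)$,
where $\epsilon(\chi_\lambda)$ is formed with $\psi\circ\tr$.

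By (K1), $\chi_\lambda=\theta_\lambda\mu_\lambda$ with $\mu_\lambda$ tame. By
\eqref{xi} and \eqref{deep}, $\theta_\lambda$ is wildly ramified of depth $r_\lambda$,
and $\theta_\lambda(1+u)=\psi(\tr(a_\lambda u))$ for $v(u)\geq r_\lambda$. Deligne's
formula for a tame twist of a wild character \cite[Lemme 4.16]{D73} gives
$$\epsilon(\chi_\lambda)=\mu_\lambda(a_\lambda)^{-1}\epsilon(\theta_\lambda).$$

Suppose that $\lambda$ is symmetric, and let $F_{\pm\lambda}$ be the field of
definition of $\{\pm\lambda\}$. Then $\theta_\lambda$ is trivial on
$F_{\pm\lambda}^\times$, and $a_\lambda$ has trace zero in
$F_\lambda/F_{\pm\lambda}$. By the Fr\"ohlich-Queyrut theorem \cite[Theorem 3]{FQ},
$\epsilon(\theta_\lambda)=\theta_\lambda(a_\lambda)=\theta_\lambda(a_\lambda)^{-1}$.

If $\lambda$ is not symmetric, then $\theta_{-\lambda}=\theta_\lambda^{-1}$, and
$$\epsilon(\theta_\lambda)\epsilon(\theta_{-\lambda})=\theta_\lambda(-1)
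=\theta_\lambda(a_\lambda)^{-1}\theta_{-\lambda}(a_{-\lambda})^{-1}.$$
Multiplying over the orbits gives \eqref{epsformula}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Apply Theorem \ref{mult} to the Whittaker model. It shows that $\pi_j$ is generic if
and only if $\inv(\xi_j)=0$. By (K3), the label of $\pi_j$ is therefore
$s\mapsto\la\inv(\xi_j),s\ra$.

Next apply Theorem \ref{mult} to the models $(G,H)$ and $(G_D,H_D)$. By Lemma
\ref{orbit}, $m(\pi_j)=1$ if $\inv(\xi_j)=\CT(c)$, and $m(\pi_j)=0$ otherwise. So
there is exactly one distinguished member, and its label is $s\mapsto\la\CT(c),s\ra$.
By Theorem \ref{recip} and Lemma \ref{eps}, this character is $\omega_\phi$. It is
quadratic because each $\rho_s$ is symplectic.
\end{proof}

\begin{proof}[Proof of Corollary \ref{maincor}]
Choose $s$ in the center of $\hat G$ with $\varpi(s)=-1$. Then $\rho_s=\rho$, and
$o_s(\phi)=1$ by Lemma \ref{cases}. The label of a representation of $G(F)$ takes the
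value $1$ at $s$. The label of a representation of $G_D(F)$ takes the value
$\varpi(s)=-1$. This proves (1). Part (2) follows from Lemma \ref{cases}, and part
(3) is proved in Section A.2.
\end{proof}

Combining (1) with Lemma \ref{orbit} gives a closed formula for the root number of a
wild parameter. If $u_{11}(c)\neq0$, then
\begin{equation}\label{hilbert}
\epsilon(\rho\circ\phi)=\big(u_{11}(c),\ u_{12}(c)^2-u_{11}(c)u_{22}(c)\big)_F .
\end{equation}

\section{Proof of the Multiplicity Formula}

In this section $G$ denotes the group $G'$ of Theorem \ref{mult}, and we write
$\pi,S,\xi$ for $\pi_j,jS,\xi_j$. Groups and spaces stand for their $F$-points.

\subsection{The inducing datum}
Let $x$ be the point of the building of $G$ fixed by $S$. Put
$r_\alpha=r_{\alpha^\vee}$. Since $p\nmid|W|$, we have $r_\alpha=-v(\alpha(\xi))$, and
so $r_{\alpha+\beta}\leq\max(r_\alpha,r_\beta)$. Using the Moy-Prasad filtrations at
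$x$ over a tame splitting field of $S$, and taking $F$-points, define the lattices
\begin{align*}
\Fk&=\Fs_{\delta+}\oplus\bigoplus_\alpha\Fg_{\alpha,\,r_\alpha/2},&
\Fk_+&=\Fs_{\delta+}\oplus\bigoplus_\alpha\Fg_{\alpha,\,(r_\alpha/2)+},&
\Fl&=\Fs_{-\delta}\oplus\bigoplus_\alpha\Fg_{\alpha,\,-r_\alpha/2}.
\end{align*}
For such a lattice $\Fm$, let $\Fm(t)$ be the lattice obtained by adding $t$ to all
the depths.

The lattice $\Fl$ is dual to $\Fk_+$. By \eqref{deep} we have
$[\Fk,\Fk]\subset\Fk(\delta)$. Hence $K'=\exp\Fk$ and $K_+=\exp\Fk_+$ are groups, and
$K'/K_+\simeq\Fk/\Fk_+$. Put $K=SK'$. This group stabilizes $\xi+\Fl$.

The root parts of $\Fk$ and $\Fk_+$ are dual to each other under the alternating form
$B_\xi(Y,Y')=\la\xi,[Y,Y']\ra$. Therefore
$$\chi(\exp Y)=\psi(\la\xi,Y\ra)$$
is a character of $K_+$, and it defines a nondegenerate commutator pairing on
$K'/K_+$.

All $r_\alpha$ are positive, so the twisted Levi sequence of $\pi$ begins with $S$.
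Yu's construction \cite{Yu} gives
$$\pi=\text{c-}\Ind_K^G\kappa,\qquad\dim\kappa=[\Fk:\Fk_+]^{1/2}.$$
The group $K_+$ acts on $\kappa$ by a character. This character agrees with $\theta$
on $\exp\Fs_{\delta+}$. It is trivial on the exponentials of the parts of $\Fk_+$ that
lie between two successive twisted Levi subalgebras. These elements generate $K_+$,
so by \eqref{xi} the character is $\chi$. It follows that
\begin{equation}\label{heis}
\tr\,\kappa\text{ vanishes on }K'\setminus K_+ .
\end{equation}

\subsection{Localization}
Put $\CU=\xi+\Fs_{-\delta}$ and $t_0=2(\dim G)^2\delta$. Note that
$R\geq2t_0+2\delta$.

\begin{lem}\label{conjlem}
\begin{enumerate}
\item For $0\le t\le t_0$, every element of $\xi+\Fl(-t)$ is conjugate to an element
of $\xi+\Fs_{-\delta-2t}$. In particular its image in $\Fc$ is generic. For $t=0$,
the conjugating element can be taken in $K'$.
\item The map $\CU\to\Fc$ is injective. For $\xi'\in\CU$ and $g\in G$, we have
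$\Ad(g)\xi'\in\xi+\Fl$ if and only if $g\in K$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) Let $\Fn$ be the root part of $\Fk(-t)$. Let $\Fm$ be the sum of
$\Fs_{-\delta-2t}$ and the root part of $\Fl(-t)$. Then $Y\mapsto[Y,\xi]$ maps $\Fn$
onto the root part of $\Fm$. Since $r_\alpha>2t+2\delta$ and
$r_\beta\le\max(r_\alpha,r_{\alpha+\beta})$, we have
$[\Fn(t'),\Fm(t'')]\subset\Fm(t'+t''+\delta)$ for $t',t''\geq0$.

Suppose that the root part of $u\in\Fm$ lies in $\Fm(t')$. Choose $Y\in\Fn(t')$ such
that $[Y,\xi]$ cancels it. Then $\Ad(\exp Y)(\xi+u)$ lies in $\xi+\Fm$, and its root
part lies in $\Fm(t'+2\delta/3)$. Repeating this gives the required conjugation in
the limit. Elements of $\xi+\Fs_{-\delta-2t}$ are generic by \eqref{deep}.

(2) Suppose that $w\xi'=\xi''$ with $\xi',\xi''\in\CU$ and $w\in W$, $w\neq1$. The
fixed space of $w$ lies in a root hyperplane. So some coroot has the form
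$\alpha^\vee=(1-w)\nu$ with $\nu\in\BX[1/|W|]$. Then
$$a_{\alpha^\vee}(\xi'')=a_\nu(\xi''-w^{-1}\xi'')=a_\nu(\xi''-\xi')$$
has valuation at least $-\delta$, contrary to \eqref{deep}. This proves injectivity.
If $\Ad(g)\xi'\in\xi+\Fl$, then by (1) there is $k\in K'$ with $\Ad(kg)\xi'\in\CU$.
Hence $kg$ centralizes $\xi'$, and so lies in $S$.
\end{proof}

For $g\in G$ put
$$H^g=g^{-1}Hg,\qquad K_g=K\cap H^g,\qquad
\CB_g=(\xi+\Fl)\cap\Ad(g^{-1})\CA .$$
Let $\Fh^g$ be the Lie algebra of $H^g$, and $\psi_H^g$ the character of $H^g$ obtained
from $\psi_H$. We have $K_+\cap H^g=\exp(\Fk_+\cap\Fh^g)$. On this group $\psi_H^g$ is
given by $\Ad(g^{-1})\Xi$. By duality, $\chi$ and $\psi_H^g$ agree on $K_+\cap H^g$ if
and only if $\CB_g\neq\emptyset$.

\begin{lem}\label{stab}
If $\CB_g\ne\emptyset$, then $K_g\subset K'$.
\end{lem}

\begin{proof}
Let $k\in K_g$. Since $k\in H^g$, the characteristic polynomial of $\Ad(k)$ has the
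form $(Z-1)^aQ(Z)^b$, with $Q(Z)=(Z-y)(Z-y^{-1})$ and $v(y)=0$. For the Whittaker
model, $y=1$. We claim that $v(y-1)>\delta$.

Suppose not. The projection onto the generalized $1$-eigenspace of $\Ad(k)$ is
$f(\Ad(k))$, where
$$f(Z)=1-\big(1-(Q(Z)/Q(1))^b\big)^a .$$
We have $f(1)=1$. The coefficients of $f$ lie in $F$ and have valuation at least
$-2ab\,v(y-1)\geq-t_0$. Take $\eta\in\CB_g$, and put $\eta'=f(\Ad(k))\eta$. Since $k$
preserves $\CB_g$, the point $\eta'$ lies in $\Ad(g^{-1})\CA$ and in
$\xi+\Fl(-t_0)$. By Lemma \ref{conjlem} and Lemma \ref{slice}, its stabilizer in $H^g$
is trivial. But $\eta'$ is fixed by the semisimple part of $k$, which is a nontrivial
element of $H^g$. This proves the claim.

Write $k=zk'$ with $z\in S$ and $k'\in K'$. The operator $\Ad(k')-1$ raises the depth
at $x$ by more than $\delta$. If $\min_\alpha v(\alpha(z)-1)\leq\delta$, then
$\Ad(k)-1$ has an eigenvalue with this valuation, which contradicts the claim. Since
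$G$ is adjoint, it follows that $z\in S_{\delta+}=\exp\Fs_{\delta+}$. Hence $k\in K'$.
\end{proof}

By Mackey's formula, Lemma \ref{stab} and \eqref{heis},
\begin{equation}\label{mackey}
\dim\Hom_H(\pi,\psi_H)=\sum_{\substack{g\in H\backslash G/K\\ \CB_g\ne\emptyset}}
\frac{\dim\kappa}{[K_g:K_g\cap K_+]} .
\end{equation}

\subsection{Integral transfer}
Fix Haar measures on $\Fg$, $\Fh$ and $\Fs$. Transport them to $G$, $H$ and $S$ by the
exponential map. Give dual spaces the dual measures. In particular this gives
measures on $\Fh^\perp=(\Fg/\Fh)^*$, hence on $\CA$, and on $\CU\subset\Fs^*$. The group
$H$ is unimodular. We compute in two ways the integral
$$I=\int_{H\backslash G}\vol(\CB_g)\,dg .$$

If $\CB_g$ is nonempty, it is a translate of $\Fl\cap(\Fh^g)^\perp$. This is the
lattice dual to the image of $\Fk_+$ in $\Fg/\Fh^g$, so
$\vol(\CB_g)=\vol(K_g\cap K_+)/\vol(K_+)$. The set $H\backslash HgK$ has volume
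$\vol(K)/\vol(K_g)$. Since $[K:K_+]=[K:K'](\dim\kappa)^2$, formula \eqref{mackey}
gives
\begin{equation}\label{first}
I=[K:K']\cdot\dim\kappa\cdot\dim\Hom_H(\pi,\psi_H).
\end{equation}

Let $\CU^+\subset\CU$ be the set of elements that are $G$-conjugate into $\CA$. It is
open and closed in $\CU$ by Section 3.2. Let $\CA^+\subset\CA$ be the set of elements
that are $G$-conjugate into $\CU$. By Lemmas \ref{slice} and \ref{conjlem},
$\CA^+\to\CU^+$ is a principal $H$-bundle.

We compute the Jacobian of this fibration at a point $\eta$, identifying the
centralizer of $\eta$ with $S$. The tangent spaces form an exact sequence
$$0\longrightarrow\Fh\xrightarrow{\ Y\mapsto B_\eta(Y,\cdot)\ }\Fh^\perp
\longrightarrow\Fs^*\longrightarrow0 .$$
Thus $\Fh$ is a Lagrangian subspace of $(\Fg/\Fs,B_\eta)$. The determinant of the
pairing between a Lagrangian subspace and its quotient is the Pfaffian. So the measure
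on $\CA^+$ is $|\mathrm{Pf}|\,dh\,d\xi'$, where $|\mathrm{Pf}|$ is the absolute
Pfaffian of $B_{\xi'}$ on $\Fg/\Fs$. By \eqref{deep}, it is constant on $\CU$. Using
Lemma \ref{conjlem} again, we obtain
$$I=|\mathrm{Pf}|\int_{\CU^+}\vol\{g\in G:\Ad(g)\xi'\in\xi+\Fl\}\,d\xi'
=|\mathrm{Pf}|\,\vol(K)\,\vol(\CU^+).$$
The root parts of $\Fk$ and $\Fk_+$ are dual under $B_\xi$, and
$\vol(\CU)=\vol(\Fs_{\delta+})^{-1}$. Therefore
$|\mathrm{Pf}|\,\vol(K')\,\vol(\CU)=[\Fk:\Fk_+]^{1/2}=\dim\kappa$. Comparing with
\eqref{first}, we get
$$\dim\Hom_H(\pi,\psi_H)=\frac{\vol(\CU^+)}{\vol(\CU)} .$$
The left side is an integer, and $\CU^+$ is open and closed. So either
$\CU^+=\emptyset$ and the multiplicity is $0$, or $\CU^+=\CU$ and the multiplicity is
$1$. This proves Theorem \ref{mult}.\qed

\section{Proof of the Reciprocity Formula}

We return to the split group $G$ over $\BQ$, and fix $s\in\hat T$. Since $W_s$ is a
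reflection group, $\Fc_s=\Ft/W_s$ is an affine space over $\BQ$. Both sides of Theorem
\ref{recip} are locally constant functions on the set of generic points of
$\Fc_s(k)$.

Consider the hyperplanes $\{a_\mu=0\}\subset\Ft$, where $\mu$ is a coroot or
$\mu\in\Lambda$. Let $\mathcal Z\subset\Fc_s$ be the union of the images of their
pairwise intersections and of the locus $u_{11}=u_{12}=u_{22}=0$. It is closed of
codimension at least $2$.

Choose a multiple $N$ of $|W|$ such that these hyperplanes, $\Fc_s$, $\mathcal Z$, the
Kostant section and Lemma \ref{slice} all have good reduction away from $N$. We also
arrange that, away from $N$, the centralizers of regular elements form a smooth group
scheme, and that the transporter between two regular elements with the same invariants
is a torsor under it. This group scheme has connected fibers, because $G$ is adjoint.

\subsection{The good places}
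In this subsection $k$ is $p$-adic with $p\nmid N$, with ring of integers $\Fo$ and
uniformizer $\pi_k$. We use an additive character of conductor $\Fo$, and write $v$ for
the valuation of $k$. We assume that $\xi$ gives a generic point of $\Fc_s(k)$ which is
integral, and whose reduction is not in $\mathcal Z$. Then the reduction $\bar\xi$ lies
on at most one of the hyperplanes. The inertia group acts through the stabilizer of
$\bar\xi$, which is generated by reflections.

\begin{lem}\label{good1}
If $a_\lambda$ is a unit for all $\lambda\in\Lambda$, then $\CT(c)=0$ and
$b_s(\xi)=1$.
\end{lem}

\begin{proof}
By Lemma \ref{slice}, $\Delta(c)$ is a unit. By Lang's theorem and Hensel's lemma, the
$H$-torsor over $c$ has a point $\eta\in\CA(\Fo)$. It has regular reduction. For the
same reasons, it is $G(\Fo)$-conjugate to $y_c$. So $\CT(c)=0$.

If $\omega$ is unramified, choose $\phi_1$ unramified. Then all factors of \eqref{b}
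are $1$.

Otherwise, inertia has image $\{1,s_\alpha\}\subset W_s$, where $a_{\alpha^\vee}$ is not
a unit. The image of $\omega$ lies in $\{1,s_\alpha\}\times W_s^\alpha$, where
$W_s^\alpha$ is the stabilizer of $\alpha$. The first component of $\omega$ is the
character $\kappa_E$ of a ramified quadratic extension $E/k$. The second is unramified.
Let $w$ be its value at Frobenius.

Let $\SL_2\to\hat G_{s,1}$ be the homomorphism attached to the root $\alpha^\vee$.
Choose a representative $\dot w$ of $w$ that commutes with its image. Choose a tame
character $\chi_E$ of $E^\times$ which extends $\kappa_E$, so that $\Ind_E^k\chi_E$ has
values in $\SL_2$. We take for $\phi_1$ the product of $\Ind_E^k\chi_E$ with the
unramified homomorphism defined by $\dot w$. Then $d\circ\phi_1$ is unramified. The
weights orthogonal to $\alpha$ have unramified fields and characters, and contribute
$1$ to \eqref{b}.

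The Galois orbits on the remaining weights correspond to the orbits of $w$ on
$\CD=\CD_\alpha$. Put $|\CD|=2n$, and let $\sgn$ be the sign of $w$ on $\CD$. The
permutation representation on these weights is $(1\oplus\kappa_E)\otimes\BC[\CD]$, where
$\BC[\CD]$ is unramified. Since $\kappa_E$ has conductor exponent $1$,
$$\epsilon(\BC[\Lambda_s])=\epsilon(\kappa_E)^{2n}\cdot\sgn=\kappa_E(-1)^n\cdot\sgn .$$
For $\lambda\in\CD$, the field $k_\lambda$ is unramified over $E$. On its units,
$\chi_\lambda=\chi_E\circ N_{k_\lambda/E}$. On the units of $E$, the character $\chi_E$
is the Legendre symbol $\ell$ of the residue field of $k$. Hence
$$\prod_{\lambda\in\Lambda_s/\Gamma}\chi_\lambda(a_\lambda)
=\ell\Big(\prod_{\lambda\in\CD}\bar a_\lambda\Big).$$

The involution $\lambda\mapsto\alpha^\vee-\lambda$ of $\CD$ commutes with $w$ and changes
the sign of $\bar a_\lambda$. Let $A$ be the product of the $\bar a_\lambda$ over a set of
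representatives for this involution. Then $\prod_{\CD}\bar a_\lambda=(-1)^nA^2$, and
Frobenius multiplies $A$ by $\sgn$. So $\ell(A^2)=\sgn$, and the last display equals
$\kappa_E(-1)^n\cdot\sgn$. Therefore $b_s(\xi)=1$.
\end{proof}

\begin{lem}\label{good2}
Suppose that $n=v(a_\lambda)>0$ for some $\lambda\in\Lambda$. Then $\la\CT(c),s\ra$ and
$b_s(\xi)$ both equal $\lambda(s)^n$ if $\lambda$ is symmetric, and both equal $1$
otherwise.
\end{lem}

\begin{proof}
Here $\bar\xi$ is regular, $\omega$ is unramified, and $\pm\lambda$ are the only weights
for which $a_\lambda$ is not a unit. So Frobenius sends $\lambda$ to $\pm\lambda$. If
$\lambda$ is symmetric, then $\lambda(s)=\pm1$.

Take $\phi_1$ unramified. Only $\pm\lambda$ can contribute to \eqref{b}, and only when
$\lambda\in\Lambda_s$. If $\lambda$ is not symmetric, then
$\chi_{-\lambda}=\chi_\lambda^{-1}$, and the two contributions cancel. If $\lambda$ is
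symmetric, then $\Ind\chi_\lambda$ is symplectic of dimension $2$. This forces
$\chi_\lambda(\pi_k)=-1$, and the contribution is $(-1)^n$. So $b_s(\xi)$ is as stated.

Let $L$ be the completed maximal unramified extension of $k$, with ring of integers
$\Fo_L$. The set $\mathcal V=\CT(c)(L)/S(\Fo_L)$ is a torsor under
$S(L)/S(\Fo_L)=\BX$, with an action of Frobenius. We have $H^1(k,S)=H^1(\Gamma,\BX)$,
and the class $\CT(c)$ is that of $\mathcal V$.

We first list the $H(\Fo_L)$-orbits on the points of $\CA(\Fo_L)$ over $c$. By Lemma
\ref{slice}, $v(\Delta(c))=n$. The reduction of the matrix $(u_{ij})$ is nonzero. After
an integral linear change of $(Y_1,Y_2)$, we may assume that $u_{11}$ is a unit. We can
then conjugate $Y_1$ to a fixed diagonal matrix. The diagonal of $Y_2$ is determined by
$c$. So is the product of its two off-diagonal entries, which has valuation $n$. Thus
there are $n+1$ orbits. They have representatives
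$$\eta_i=\Ad(\varpi(\pi_k)^i)\eta_0,\qquad 0\leq i\leq n .$$

Choose $g_i\in G(\Fo_L)$ with $\Ad(g_i)y_c=\eta_i$, and let $x_i\in\mathcal V$ be the
class of $Hg_i$. The set $\{x_0,\dots,x_n\}$ is the image in $\mathcal V$ of
$\{g\in G(\Fo_L):\Ad(g)y_c\in\CA\}$, so it is stable under Frobenius. The element
$g_j^{-1}\varpi(\pi_k)^{j-i}g_i$ lies in $S(L)$, and its class in $\BX$ is $x_i-x_j$. By
the Cartan decomposition, $x_i-x_j\in(j-i)\Lambda$. All weights have the same length. By
the case of equality in the triangle inequality, there is $\nu\in\Lambda$ such that
$x_i=x_0-i\nu$ for all $i$.

We claim that $\nu=\pm\lambda$. The cocharacter $\nu'=g_0\nu g_0^{-1}$ centralizes
$\eta_0$, and $\nu'(\pi_k)\in G(\Fo_L)\varpi(\pi_k)$. Hence the reductions of $\nu'$ and
$\varpi$ define the same filtration of $\bar\Fg$. So they define the same parabolic
subgroup, and are conjugate under its unipotent radical. The Lie algebra of this
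parabolic subgroup contains $\bar\eta_0$. Therefore
$$a_\nu=\la d\nu'(1),\eta_0\ra\equiv\la d\varpi(1),\eta_0\ra=0\pmod{\pi_k},$$
which proves the claim.

If Frobenius fixes $\lambda$, it fixes $x_0$, and $\CT(c)=0$. If Frobenius negates
$\lambda$, it sends $x_0$ to $x_n$. Then $\CT(c)$ is the class of the cocycle with value
$\pm n\lambda$ at Frobenius, and its pairing with $s$ is $\lambda(s)^n$.
\end{proof}

\subsection{The global argument}
Let $k$ now be any $p$-adic field, and let $c_0\in\Fc_s(k)$ be generic. Choose a totally
imaginary number field $\mathbb K$ and a place $v_0$ with $\mathbb K_{v_0}=k$. Let
$\Sigma$ be a finite set of finite places that contains $v_0$ and the divisors of $N$.
We take it so large that, outside $\Sigma$, the variety $\Fc_s\setminus\mathcal Z$ has
integral points.

The complement of a closed subset of codimension at least $2$ in an affine space
satisfies strong approximation away from the archimedean places
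\cite[Proposition 3.6]{CX}. So there is a point $c_1\in\Fc_s(\mathbb K)$ with the
following properties.
\begin{itemize}
\item At $v_0$, it is so close to $c_0$ that both sides of Theorem \ref{recip} have the
same values at $c_0$ and at $c_1$.
\item At the other places of $\Sigma$, it is the image of a generic point of
$\Ft(\mathbb K_v)$. This is an open condition.
\item At each finite place outside $\Sigma$, it is integral, with reduction not in
$\mathcal Z$.
\end{itemize}

Choose $\xi\in\Ft(\bar{\mathbb K})$ over $c_1$, and let $c$ be its image in $\Fc$. We
obtain a torus $S$ over $\mathbb K$ and a class $\CT(c)\in H^1(\mathbb K,S)$. The element
$s$ is Galois invariant. By global Tate-Nakayama duality,
$$\prod_v\la\CT(c)_v,s\ra=1 .$$

Choose a global lift $\phi_1$ of $\omega$, and use its localizations in \eqref{b}, as
Lemma \ref{indep} permits. Then $d\circ\phi_1$ and the $\chi_\lambda$ are id\`ele class
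characters, evaluated at the global elements $-1$ and $a_\lambda$. The global root number
of $\BC[\Lambda_s]$ is that of a product of Dedekind zeta functions, so it is $1$. Hence
$$\prod_v b_{s,v}(\xi)=1 .$$

At the archimedean places, and at the places of $\Sigma\setminus\{v_0\}$, the local
homomorphism $\omega$ is trivial. There $S$ is split, and by Lemma \ref{indep} we may
compute $b_s$ with the trivial lift. So both local factors are $1$. At the finite places
outside $\Sigma$, the local factors agree by Lemmas \ref{good1} and \ref{good2}.
Therefore they also agree at $v_0$. This proves Theorem \ref{recip}.\qed

\appendix

\section{The Sign $o_s$}

\subsection{The cases where it is trivial}
If $\phi$ is discrete and $s\in S_\phi$, then $\hat G_s$ is semisimple.

\begin{lem}\label{cases}
Suppose that $\hat G_s$ is semisimple. Then $\sigma\in2\BX$, and so $o_s=1$, unless
$G=E_7$ and $\hat G_s$ has type $A_3\times A_1\times A_3$.
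\end{lem}

\begin{proof}
Since $G$ is adjoint, $\sigma\in2\BX$ if and only if $|\CD_\beta|$ is even for every root
$\beta$. By Section 2.2, $|\CD_\beta|$ is even when $\beta^\vee(s)=1$. This settles the
case of central $s$, which is the only case for $\PGL_6$. For the other groups, the number
$n_\beta$ of weights $\lambda\in\Lambda$ with $\la\beta,\lambda\ra=1$ is $4$, $8$, $12$ or
$16$.

Suppose that $s^2$ is central. It acts on $\rho$ by $\pm1$. If it acts by $-1$, then
$\Lambda_s=\emptyset$. If it acts by $1$ and $\beta^\vee(s)=-1$, then
$\lambda\mapsto\beta^\vee-\lambda$ exchanges $\CD_\beta$ with its complement among these
$n_\beta$ weights. So $|\CD_\beta|=n_\beta/2$ is even.

By the Borel-de Siebenthal classification, $s^2$ is central unless $G=E_7$ and $\hat G_s$
has type $A_5\times A_2$ or $A_3\times A_1\times A_3$. In the first case, $s$ is the
product of a central element and an element $s'$ of order $3$. Then $\Lambda_s$ is either
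empty or equal to $\{\lambda:\lambda(s')=1\}$. In the latter case, let $\zeta$ be a
primitive cube root of unity. The sum of the weights with $\lambda(s')=\zeta$ is
$W_s$-invariant, hence zero. So $\sigma$ is also the sum of a set of representatives of
$\Lambda/\pm1$. It lies in $2\BX$ by the central case.
\end{proof}

\subsection{The counterexample for $E_7$}
Let $\varpi_4$ be the fundamental weight of $\hat G=E_7$ at the trivalent node. It lies in
the root lattice, and $(\varpi_4,\varpi_4)=12$ when the roots have square length $2$.
Regard $\varpi_4$ as a cocharacter of $\hat T$, and put $s=\varpi_4(\sqrt{-1})$. Then
$\hat G_s$ has type $A_3\times A_1\times A_3$.

On $\Lambda$, the pairing $(\varpi_4,\lambda)$ takes the values $\pm3,\pm2,\pm1,0$, with
multiplicities $4,6,12,12$ respectively. So we may take for $\sigma$ the sum of the six
weights with $(\varpi_4,\lambda)=2$. This sum is fixed by the stabilizer of $\varpi_4$ in
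$W$, and $(\varpi_4,\sigma)=12$. Hence
$$\sigma=\varpi_4\notin2\BX .$$

Let $S$ be the unramified torus on which Frobenius acts by a Coxeter element of $W_s$. It
is anisotropic. Choose a character $\theta$ of $S(F)$ that satisfies \eqref{deep}, and let
$\phi$ be the corresponding wild parameter. Then $s\in S_\phi$.

The element $\sigma(-1)\in S(F)$ has order $2$, and $p$ is odd. So there is a character
$\theta'$ of $S(F)/S(F)_{0+}$ with $\theta'(\sigma(-1))=-1$. Let $\phi'$ be the parameter
obtained by replacing $\theta$ with $\theta\theta'$. The two parameters have the same
centralizer and the same element $\xi$. By Section 5, the distinguished members of
$\Pi_\phi$ and $\Pi_{\phi'}$ have the same label $\la\CT(c),\cdot\ra$. But
\eqref{epsformula} and \eqref{twist} give
$$\epsilon(\rho_s\circ\phi')=-\epsilon(\rho_s\circ\phi).$$
So Conjecture \ref{conj} fails for $\phi$ or for $\phi'$. This proves Corollary
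\ref{maincor}(3).

\begin{rmk}
The same anomaly is visible for parameters with values in $\hat T$. For these, $s$ lies in
the identity component of the centralizer, so a character of the component group must take
the value $1$ at $s$. However, $\epsilon(\rho_s\circ\phi)=(\sigma\circ\phi)(-1)$ can be
$-1$. The factor $o_s(\phi)$ cancels this sign. We expect the formula of Theorem
\ref{main} to be the correct one for all tempered parameters.
\end{rmk}

\end{document}
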